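# Components of Newton strata and Igusa varieties at arbitrary parahoric level

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the irreducible and the connected components of the ℚ-non-basic Newton strata of Shimura varieties of Hodge type, at every prime and every parahoric level. We transfer the result to abelian type. The group may be wildly ramified or non-quasi-split at $p$. The main step is a computation of the components of Igusa varieties, using the local geometry of $\mathrm{Bun}_G$.

## 1. Introduction

Fix a prime $p$. Put $k=\overline{\mathbb F}_p$ and $L=W(k)[1/p]$, with Frobenius $\sigma$. Let $(G,\mathfrak X)$ be a Shimura datum, $\mu$ the inverse of its Hodge cocharacter, and $E$ a $p$-adic completion of its reflex field. Let $K=K_pK^p$, with $K^p$ sufficiently small and $K_p$ parahoric. Let $\breve K\subset G(L)$ be the corresponding parahoric subgroup.

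Write $\mathscr S_K$ for the Pappas–Rapoport canonical integral model over $\mathcal O_{\breve E}$, and $S_K$ for its special fibre. For $[b]\in B(G,\mu)$, let $S_K^{b}$ be the Newton stratum. Let $S^{+,b}$ be its intersection with a connected component $\mathscr S^+$ of $\mathscr S_K$. The $\sigma$-centralizer $J_b\subset G(L)$ acts on the affine Deligne–Lusztig variety
$$X(b)=\{g\in G(L)/\breve K:\ g^{-1}b\sigma(g)\in \breve K\,\mathrm{Adm}(\mu)\,\breve K\}.$$
The universal shtuka gives a continuous map $|S_K^b|\to J_b\backslash|X(b)|$. Call $b$ **ℚ-non-basic** if its image in every ℚ-simple factor of $G^{\rm ad}$ is non-basic. We write $\mathrm{Irr}$ for the set of irreducible components.

### Previous results

Chai and Oort [CO] proved that non-supersingular Newton strata of Siegel varieties are irreducible. Achter [A] proved the analogue for $\mathrm{GU}(1,n-1)$ at an inert prime and hyperspecial level. Such statements are understood on each connected component of the Shimura variety.

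The strongest general results I know are the following. Both concern Hodge type.

* Van Hoften and Xiao [vHX], building on [vH], determine the components of Igusa varieties and Newton strata. They assume that $p>2$, that $G_{\mathbb Q_p}$ is tamely ramified, and that $K_p$ is a connected very special parahoric, so that $G_{\mathbb Q_p}$ is quasi-split. They also assume that $G^{\rm der}$ is simply connected and that $J_b^{\rm der}$ has no compact factor.
* Kret and Shin [KS] determine the components of all ℚ-non-basic Igusa varieties at hyperspecial level.

### New results

**Theorem A.** *Let $(G,\mathfrak X)$ be of Hodge type, $p$ any prime, and $K_p$ any parahoric subgroup. Let $[b]\in B(G,\mu)$ be ℚ-non-basic. For every connected component $\mathscr S^+$, the map above induces bijections*
$$\mathrm{Irr}(S^{+,b})\cong J_b\backslash \mathrm{Irr}\,X(b),\qquad \pi_0(S^{+,b})\cong J_b\backslash\pi_0X(b).$$
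*The same holds for the integral models of abelian type described in (F7) below.*

Let $\mathrm{Ig}^b$ be the perfect Igusa variety with infinite level at all primes. Put $\Pi_b=\pi_0(\mathrm{Ig}^b)$. Let $P$ be the set of geometric components of the Shimura variety at infinite level. Write $\rho:G^{\rm sc}\to G$ for the simply connected cover of $G^{\rm der}$, and put $A_p=G(\mathbb Q_p)/\rho G^{\rm sc}(\mathbb Q_p)$.

**Theorem B.** *Let $(G,\mathfrak X)$ be of Hodge type, $p$ any prime, and $[b]\in B(G,\mu)$ ℚ-non-basic. There is a $G(\mathbb A_f^p)\times J_b$-equivariant homeomorphism $\Pi_b\cong P$. Here $J_b$ acts on $P$ through the natural surjection $J_b\to A_p$.*

Thus all the hypotheses above on $p$, on ramification, on $K_p$, on $G^{\rm der}$ and on $J_b$ are removed. The hypothesis on $b$ cannot be dropped, as supersingular points on modular curves show.

**Corollary C.** *Keep the setting of Theorem A.*

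1. *At any parahoric level, $S^{+,b}$ is connected if $(b,\mu)$ is Hodge–Newton irreducible.*
2. *At hyperspecial level, $S^{+,b}$ is connected. Its number of irreducible components is the weight multiplicity $\dim V_\mu(\lambda_b)_{\rm rel}$ of [ZZ]. In particular it is irreducible if $G^{\rm ad}_{\mathbb Q_p}$ is split.*
3. *Let $G=\mathrm{GU}(1,n-1)$, with $n\ge3$, for an imaginary quadratic field in which $p$ is inert. Allow either hermitian space at $p$, and any parahoric. Write the reductive quotient of the corresponding parahoric of the unitary group as $\mathrm U_{n_0}\times \mathrm U_{n_1}\times\prod_i\mathrm{Res}_{\mathbb F_{p^2}/\mathbb F_p}\mathrm{GL}_{d_i}$. Let $j\geq1$, and let $b$ be the class whose slopes other than $\frac12$ are $\frac12\pm\frac1{2j}$. Then the irreducible components of $S^{+,b}$ are disjoint, and their number is the coefficient of $T^j$ in*
$$\prod_{\epsilon=0,1}\bigl(1+T+\dots+T^{\lfloor n_\epsilon/2\rfloor}\bigr)\ \prod_i\bigl(1+2T+\dots+(d_i+1)T^{d_i}\bigr).$$

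Achter's theorem is the case $n_0=n$ of (3). In Hodge type, (2) already follows by combining [KS] with the method of [vHX].

### Method

The Fargues–Scholze chart $\widetilde{\mathcal M}_b$ gives a family of maps from the basic Igusa variety to $\Pi_b$. The family is parametrized by the semistable locus of $\widetilde{\mathcal M}_b$, which is connected. Strong approximation then shows that the family reduces to a single map. This replaces the Honda–Tate theory in [vHX] and the trace formula in [KS].

Degeneration to the basic locus follows [CO, vH], and the $\ell$-adic monodromy argument goes back to Chai [Ch]. The passage from Igusa varieties to Newton strata follows [vHX].

## 2. Results used

Except in (F7) and where stated otherwise, $(G,\mathfrak X)$ is of Hodge type. All actions are written on the left. We pass freely between $k$-schemes and their perfections. Let $C$ be the completed algebraic closure of $E$. Fix a finite field $\Lambda$ of characteristic different from $p$, and write $\mathcal C(\Pi)$ for the locally constant functions $\Pi\to\Lambda$.

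**(F1) Integral models** [PR, DHKZ1, KMS]. The scheme $\mathscr S_K$ is normal and flat. For a suitable Hodge embedding $G\subset\mathrm{GSp}(V)$, it is finite over a moduli scheme $\mathcal A_g$ of principally polarized abelian varieties with prime-to-$p$ level. Let $A$ be the resulting abelian scheme. Every $G$-invariant tensor on $V$ has $\ell$-adic realizations and a horizontal crystalline realization over $S_K$. The basic locus is nonempty.

**(F2) Leaves and Igusa varieties** ([DHKZ2, §§4–6], [vHS, §6]; see also [O2, HK, Kim]). Represent $[b]$ by an element of $\breve K\mathrm{Adm}(\mu)\breve K$, and let $C_b\subset S_K$ be its central leaf.

* The leaf is open and closed in the locus where $A[p^\infty]$ has a fixed geometric isomorphism class. That locus is closed in the locus where $A$ has the same Newton polygon.
* The leaf is smooth, since its completed local rings at closed points are all isomorphic. It has pure dimension $d_b=\langle2\rho_G,\nu_b\rangle$, which is zero exactly when $b$ is basic.
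* The group $G(\mathbb A_f^p)\times J_b$ acts continuously on $\mathrm{Ig}^b$. The map $\mathrm{Ig}^b\to C_b$ is a pro-étale torsor under $K^p\times H_b$, with $H_b\subset J_b$ compact open.
* The orbits of $G(\mathbb A_f^p)\times J_b$ on $\mathrm{Ig}^b(k)$ are the classes under tensor-preserving quasi-isogeny. The stabilizer of $x$ is $I_x(\mathbb Q)$, where $I_x$ is the ℚ-group of tensor-preserving self-quasi-isogenies of $A_x$.

It follows that $\Pi_b$ is profinite, with finitely many orbits under each compact open subgroup. The connected components of $\mathrm{Ig}^b_{K^p}=\mathrm{Ig}^b/K^p$ are irreducible.

**(F3) Product formula** [DHKZ2, §§4, 6; HK]. There is a pro-étale $J_b$-torsor
$$\mathrm{Ig}^b_{K^p}\times X(b)\to S_K^b.$$
Its restriction to $g\in X(b)(k)$ is the projection to the leaf of $g^{-1}b\sigma(g)$. Its restriction to $y\in\mathrm{Ig}^b_{K^p}(k)$ extends to a uniformization map from the Rapoport–Zink space. This map induces isomorphisms of completed local rings [PR, GLX].

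**(F4) The Igusa stack** [DHKZ2, Theorem I and §§4, 8]. Let $\mathrm{Sh}^\circ_{K^p}$ be the good reduction locus over $C$, with infinite level at $p$. Let $\mathrm{Fl}$ be the flag variety over $C$. There is a v-stack $\mathrm{Igs}_{K^p}$, with a qcqs map $f$ to the open substack of $\mathrm{Bun}_G$ given by $B(G,\mu)$, such that
$$\mathrm{Sh}^\circ_{K^p}=\mathrm{Igs}_{K^p}\times_{\mathrm{Bun}_G}\mathrm{Fl}$$
compatibly with Hecke actions.

The fibre of $f$ over a rank one geometric point identified with $\mathcal E_b$ has $\pi_0=\Pi_b/K^p$. The sheaf $f_*\Lambda$ is étale and commutes with base change. On the stratum of $b$ it is given by the $J_b$-representation $\mathcal C(\Pi_b/K^p)$. For a v-stack $Y$ over the target of $f$, put
$$\mathcal F(Y)=\varinjlim_{K^p}H^0(Y\times_{\mathrm{Bun}_G}\mathrm{Igs}_{K^p},\Lambda).$$

We record a consequence. Let $\xi\in \mathrm{Sh}^\circ_{K^p}(C)$ reduce to $x\in C_b(k)$, and let $\tilde x\in\mathrm{Ig}^b_{K^p}(k)$ lie over $x$. Let $\Phi_t\subset \mathrm{Sh}^\circ_{K^p}$ be the fibre over $t=\pi_{\rm HT}(\xi)$. Under uniformization through $\tilde x$, the point $\xi$ comes from a point $m$ of the Rapoport–Zink tower specializing to the base point. This gives an isomorphism $\mathcal E_t\cong\mathcal E_b$. Let $\xi_y$ be the image of $m$ under uniformization through $y$. Then:

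> $(*)$ The map $\mathrm{Ig}^b_{K^p}(k)\to\Phi_t(C)$, $y\mapsto\xi_y$, induces the identification of components in (F4). We have $\xi_{\tilde x}=\xi$, and $\xi_y$ reduces to the image of $y$ in $C_b$.

**(F5) Geometry of $\mathrm{Bun}_G$** [FS, IV.1.19 and its proof, IV.1.22, V.3.7, V.4.2]. These statements hold for any reductive group over $\mathbb Q_p$.

* $\mathrm{Bun}_G$ is cohomologically smooth of dimension $0$. Its stratum $\mathrm{Bun}_G^b$ is cohomologically smooth of dimension $-d_b$.
* The map $[\mathrm{Fl}/G(\mathbb Q_p)]\to\mathrm{Bun}_G\times\mathrm{Spd}\,C$ is cohomologically smooth.
* Let $\widetilde{\mathcal M}_b$ classify bundles with a filtration ordered oppositely to the Harder–Narasimhan filtration, and with graded bundle identified with $\mathcal E_b$. Then $[\widetilde{\mathcal M}_b/J_b]\to\mathrm{Bun}_G$ is cohomologically smooth, with image the generizations of $b$. In particular $\widetilde{\mathcal M}_b\to\mathrm{Bun}_G$ is universally open.
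* For an étale sheaf of $\Lambda$-modules on $\widetilde{\mathcal M}_b$, global sections map isomorphically to the stalk at the split point $0$. In particular $\widetilde{\mathcal M}_b$ is connected.

**(F6) The boundary** [MP, Theorem 4.1.5]. There is a toroidal compactification $S_K^{\rm tor}$ mapping to the minimal compactification $\mathcal A_g^*$. Its completed local ring at a closed boundary point is $R=R_0\widehat\otimes_kR_1$. Here $R_1$ is a completed local ring of a normal toric variety, and the preimage $W^0\subset\mathrm{Spec}\,R$ of $S_K$ is the preimage of the open torus.

The abelian part $B$ of the degeneration is defined over $R_0$. At geometric points of $W^0$,
$$A[p^\infty]\cong B[p^\infty]\times(\mu_{p^\infty}\times\mathbb Q_p/\mathbb Z_p)^{g-\dim B}.\tag{1}$$
Extend the Ekedahl–Oort strata to $\mathcal A^*_{g,k}$ by giving a boundary point $B$ the type of the right side of (1). The extended strata are quasi-affine [O1, §6; Bx].

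**(F7) Abelian type.** Models of abelian type are constructed from quotients of connected components of Hodge type models. See [KPZ, DY] for $p>2$, and [MW, Theorem D and §6] for all $p$. We use only the following property. After a finite extension of the base, each connected component $\mathscr S_2^+$ receives a surjective morphism from a component $\mathscr S^+$ of a Hodge type model. The two models have the same adjoint datum and, up to conjugacy, the same adjoint parahoric. The morphism is compatible with the adjoint shtukas.

## 3. Group theory

Choose a $z$-extension $1\to Z'\to\tilde G\to G_{\mathbb Q_p}\to1$ to which the class of $\mu$ lifts as a class $\tilde\mu$ defined over $E$ [MS, §3]. Let $\det:\tilde G\to D=\tilde G/G^{\rm sc}$ be the quotient map. By Kneser's theorem and Hilbert 90, $A_p=D(\mathbb Q_p)/\det Z'(\mathbb Q_p)$.

Let $\Gamma_0$ be the inertia group. Let $A_p^0$ be the kernel of the surjective Kottwitz map $\kappa:A_p\to\pi_1(G)_{\Gamma_0}^\sigma$. Since $Z'$ is induced, $A_p^0$ is the image of the parahoric subgroup of $D(\mathbb Q_p)$.

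Let $\tilde J_b$ and $J_b^{\rm sc}$ be the fixed groups of $\mathrm{Ad}(b)\sigma$ in $\tilde G(L)$ and $G^{\rm sc}(L)$. Then $J_b=\tilde J_b/Z'(\mathbb Q_p)$. So $\det$ induces a map $\mathrm{ab}:J_b\to A_p$, whose kernel is the image of $J_b^{\rm sc}$.

**Lemma 1.**

1. *The map $\mathrm{ab}$ is surjective.*
2. *The group $K_p$ has image $A_p^0$ in $A_p$. So does the stabilizer in $J_b$ of any irreducible or connected component of $X(b)$.*
3. *The sets $J_b\backslash\mathrm{Irr}\,X(b)$ and $J_b\backslash\pi_0X(b)$ do not change on passing to $G^{\rm ad}$.*

*Proof.* (1) The algebraic group underlying $J_b^{\rm sc}$ is an inner form of a Levi subgroup of the quasi-split form of $G^{\rm sc}$. Its derived group is simply connected and its cocentre is an induced torus. Hence its $H^1(\mathbb Q_p,-)$ vanishes.

(2) All these groups lie in $\ker\kappa$, since $\kappa$ is locally constant on the affine flag variety.

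For the other inclusion, let $\breve I\subset\breve K$ be a $\sigma$-stable Iwahori subgroup. Let $T$ be the maximal torus defining the Iwahori–Weyl group. A subscript $0$ denotes the parahoric subgroup of a torus. Since $T^{\rm sc}_L$ is induced, the sequence
$$1\to T^{\rm sc}(L)_0\to\tilde T(L)_0\to D(L)_0\to1$$
is exact. By Lang's theorem, $T(L)_0^{\mathrm{Ad}(x)\sigma}$ therefore maps onto $A_p^0$, for every $x$ in the Iwahori–Weyl group. Taking $x=1$ settles the case of $K_p$.

For stabilizers we argue as in [ZZ, §3.1]. The preimage of $X(b)$ in $G(L)/\breve I$ is a finite union of varieties $X_w(b)$. So it suffices to treat irreducible components of $X_w(b)$.

Deligne–Lusztig reduction [He, §4; HN] reduces this to $w$ of minimal length in its $\sigma$-conjugacy class. Indeed, each step is either a $J_b$-equivariant homeomorphism, or an equivariant decomposition into an $\mathbb A^1$-bundle and a $\mathbb G_m$-bundle over varieties attached to shorter elements.

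In the terminal case we may take $b=\dot x$ with $x$ $\sigma$-straight. Then $X_w(b)$ is a disjoint union of $J_b$-translates of a classical Deligne–Lusztig variety, in the flag variety of an $\mathrm{Ad}(\dot x)\sigma$-stable parahoric [He, Theorem 4.8]. Each component of a classical Deligne–Lusztig variety is stabilized by the rational points of a Borel subgroup. So each stabilizer contains a conjugate of $T(L)_0^{\mathrm{Ad}(x)\sigma}$.

(3) The values of $\kappa$ on $X(b)$ lie in one coset of $\pi_1(G)^\sigma_{\Gamma_0}$. By (1), $J_b$ is transitive on this coset. Fix one fibre $X(b)^\omega$. By (2), the sets in question are the sets of $J_b^{\rm sc}$-orbits of components of $X(b)^\omega$. Finally, $X(b)^\omega$ maps isomorphically to the corresponding fibre for $G^{\rm ad}$, because the components of the perfect affine flag varieties do. ∎

By [D1, 2.1.14–15], $P$ is a torsor under $G(\mathbb A_f)/\overline{G(\mathbb Q)_+}$, and $\rho G^{\rm sc}(\mathbb A_f)$ acts trivially. By the reciprocity law [D1, 2.6.3], the inertia group of $E$ acts on $P$ through the image of $\mathcal O_E^\times$ under the reflex norm $E^\times\to D(\mathbb Q_p)\to A_p$. This image lies in $A_p^0$, so it acts trivially on $P/K$. Since $\mathscr S_K$ is normal and flat,
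$$\pi_0(\mathscr S_K)=P/K=P/(K^p\times A_p^0).\tag{2}$$

Fix from now on a prime $\ell\ne p$ at which $G$ splits.

**Lemma 2.** *If $R\subset G_{\mathbb Q_\ell}$ is reductive and $G(\mathbb Q_\ell)/R(\mathbb Q_\ell)$ is compact, then $R\supset G^{\rm der}$.*

*Proof.* The variety $G/R$ is affine. Each root subgroup gives a polynomial map $\mathbb G_a\to G/R$ that is bounded on $\mathbb Q_\ell$, hence constant. ∎

## 4. The basic Igusa variety

Let $\beta$ represent the basic class. The next proposition is the familiar basic uniformization; compare [RZ, HZZ, vHS]. We include a proof, following the method of [Ki], to show that no hypothesis at $p$ is needed.

**Proposition 3.** *For basic $x$, the group $I=I_x$ is an inner form of $G$ with $I^{\rm ad}(\mathbb R)$ compact. The realizations identify $I(\mathbb A_f)$ with $G(\mathbb A_f^p)\times J_\beta$, compatibly with the inner twisting. Moreover $\Pi_\beta\cong I(\mathbb A_f)/I(\mathbb Q)$.*

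*Proof.* By positivity of the Rosati involution, $I(\mathbb R)$ is compact modulo scalars. So $I$ is reductive. It contains the centre of $G$, as one sees by lifting $x$ to characteristic zero. Basic leaves are finite, so (F2) shows that $I(\mathbb Q_\ell)$ is cocompact in $G(\mathbb Q_\ell)$. Lemma 2 gives $\dim I=\dim G$. The realization maps at all finite places are therefore isomorphisms.

Let $T\subset I$ be a maximal torus that is elliptic at $p$. Let $\lambda$ be a cocharacter of $T$ in the class of the Hodge cocharacter. Its Galois average at $p$ is central. So $\lambda$ defines an admissible filtration on the isocrystal of $x$, as in the proof of [Ki, Theorem 2.2.3].

By uniformization, a point isogenous to $x$ has a lift with this Hodge filtration. The action of $T$ lifts and fixes the tensors. We obtain an embedding $i_x:T\to G$, and the lift is a special point with Hodge cocharacter $i_x\lambda$.

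Comparison at $\ell$ shows that $i_x$ identifies the root data of $I$ and $G$. Hence it extends to an isomorphism $I_{\overline{\mathbb Q}}\cong G_{\overline{\mathbb Q}}$, unique up to conjugation by $T$. This is an inner twisting. By the comparison isomorphisms, each local realization is conjugate to it on $T$, and hence on $I$.

It remains to show that any two basic points $x,y$ are isogenous. The inner twists $I_x$ and $I_y$ agree at every place. The Hasse principle for adjoint groups therefore identifies them. Use the same $(T,\lambda)$ for both points, and replace the points by the reductions of the resulting special points.

The transporter $Q\subset G$ from $i_x$ to $i_y$ is a $T$-torsor whose pushout to $G$ is trivial. It has a real point. Indeed, after conjugation by $G(\mathbb R)$ the two Hodge structures agree. Their centralizer is compact modulo centre, so its maximal tori are conjugate over $\mathbb R$ and its Weyl group is realized over $\mathbb R$.

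Points of $Q$ are tensor-preserving morphisms of Hodge structures. So $Q\times^TI$ is an $I$-torsor of tensor-preserving quasi-isogenies between $A_x$ and $A_y$. It is trivial at each finite place, because the realizations of $x$ and $y$ are isomorphic. It is trivial at infinity because $Q(\mathbb R)\neq\emptyset$. Its class in $H^1_{\rm ab}(\mathbb Q,I)=H^1_{\rm ab}(\mathbb Q,G)$ is zero. By [Bo, §5] it is trivial. ∎

Let $\overline\Pi$ be the quotient of $\Pi_\beta$ given by $I(\mathbb A_f)/\overline{I(\mathbb Q)\rho I^{\rm sc}(\mathbb A_f)}$. Both $\overline\Pi$ and $P$ are homogeneous under $G(\mathbb A_f^p)\times A_p$.

Call a connected normal subgroup $M\subset G^{\rm der}_{\mathbb Q_\ell}$ **large** if it projects nontrivially to every ℚ-simple factor of $G^{\rm ad}$.

**Lemma 4.**

1. *If $M$ is large, every $M^{\rm sc}(\mathbb Q_\ell)$-invariant element of $\mathcal C(\Pi_\beta)$ lies in $\mathcal C(\overline\Pi)$.*
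2. *Every $G(\mathbb A_f^p)\times A_p$-equivariant map $\overline\Pi\to P$ is bijective.*

*Proof.* (1) By strong approximation, $M^{\rm sc}(\mathbb Q_\ell)I^{\rm sc}(\mathbb Q)$ is dense in $I^{\rm sc}(\mathbb A_f)$. Also $I(\mathbb A_f)$ normalizes the image of $M^{\rm sc}(\mathbb Q_\ell)$. The claim follows.

(2) The groups $G$ and $I$ have the same abelianized cohomology $H^0_{\rm ab}$ [Bo]. In particular
$$G(\mathbb A_f)/\rho G^{\rm sc}(\mathbb A_f)=I(\mathbb A_f)/\rho I^{\rm sc}(\mathbb A_f).$$
It suffices to show that the class of each $\gamma\in G(\mathbb Q)_+$ in $H^0_{\rm ab}(\mathbb Q)$ comes from $I(\mathbb Q)$. The obstruction lies in $H^1(\mathbb Q,I^{\rm sc})$, which injects into $H^1(\mathbb R,I^{\rm sc})$. It vanishes there, because $G(\mathbb R)_+=Z_G(\mathbb R)\,\rho G^{\rm sc}(\mathbb R)$ and $Z_G=Z_I$. ∎

## 5. Degeneration to the basic locus

**Lemma 5.** *A connected component $Z$ of a non-basic leaf is not closed in $S_K$.*

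This is a form of the well-positionedness of leaves; compare [MW, Theorem F].

*Proof.* Suppose $Z$ is closed. Let $Y\supset Z$ be the locus where $A[p^\infty]$ has the same geometric isomorphism class $\mathbb X$ as on $Z$. By (F2), $Z$ is an irreducible component of $Y$.

Let $y$ be a closed boundary point of the closure of $Z$ in $S_K^{\rm tor}$, and use the notation of (F6). The map $\mathrm{Spec}\,R\to S_K^{\rm tor}$ is flat. So we may choose a prime $\mathfrak q\subset R$ minimal among those lying over the generic point of $Z$. Put $\mathfrak p=\mathfrak q\cap R_0$.

The ring $(R_0/\mathfrak p)\widehat\otimes_kR_1$ is a domain (EGA IV, 7.5.7). So $\mathfrak pR$ is a point of $W^0$ that generizes $\mathfrak q$. By (1) it maps into $Y$, hence to the generic point of $Z$. Therefore $\mathfrak q=\mathfrak pR$.

Let $\mathfrak m_0$ be the maximal ideal of $R_0$. Then $\mathfrak m_0R$ is a point of $W^0$ and a specialization of $\mathfrak q$. As $Z$ is closed, this point maps into $Z$. So the right side of (1), formed with $B_y$, is isomorphic to $\mathbb X$.

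The closure of the image of $Z$ in $\mathcal A^*_{g,k}$ thus lies in one Ekedahl–Oort stratum. It is proper and quasi-affine, hence a point. This contradicts $\dim Z>0$ and the finiteness in (F1). ∎

By (F5), each $v\in\mathcal C(\Pi_b)$ extends uniquely to a section $\tilde v\in\mathcal F(\widetilde{\mathcal M}_b)$. Let $z$ be a geometric point of $\widetilde{\mathcal M}_b$, together with an isomorphism $\mathcal E_z\cong\mathcal E_{b'}$. Then $v\mapsto\tilde v(z)$ is a homomorphism of $\Lambda$-algebras. By Stone duality it comes from a continuous $G(\mathbb A_f^p)$-equivariant map
$$s_z:\Pi_{b'}\to\Pi_b.$$

**Proposition 6.** *Let $e\subset\Pi_b$ be open, closed and $K^p$-stable. Let $x_0\in C_b(k)$ be the image of a point of $\mathrm{Ig}^b$ whose component lies in $e$. Then there are points $x_0,\dots,x_r\in S_K(k)$, lying in connected components $Z_j$ of leaves $C_{b_j}$, such that:*

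1. *$x_{j+1}\in\overline{Z_j}$ for $j<r$, and $x_r$ is basic;*
2. *for each $j$ there are $c_j\in\Pi_{b_j}$ above $Z_j$ and a point $z_j$ with $s_{z_j}(c_j)\in e$.*

*Proof.* Let $v$ be the characteristic function of $e$. View $\tilde v$ as a locally constant function on $\widetilde{\mathcal M}_b\times_{\mathrm{Bun}_G}\mathrm{Sh}^\circ_{K^p}$. Let $U\subset|\mathrm{Sh}^\circ_{K^p}|$ be the image of its support. It is $K_p$-stable, and it is open by (F5). So it is the preimage of an open subset $U_K$ of the good reduction locus at level $K$.

By (F4), the components of a geometric fibre $\Phi_t$ do not change under extension of the algebraically closed base field. Hence $U\cap\Phi_t$ is a union of components of $\Phi_t$. They are the components that some $s_z$ sends into $e$.

We construct points $\xi_j\in U(C)$ with reductions $x_j$. By $(*)$, this gives (2). For $\xi_0$, take any lift of $x_0$. It lies in $U$ by $(*)$, using $z=0$.

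Suppose $\xi_j$ has been constructed and $x_j$ is not basic. Let $\Phi\subset U$ be the component through $\xi_j$ of its Hodge–Tate fibre. It is closed in $|\mathrm{Sh}^\circ_{K^p}|$. The projection to level $K$ and the specialization map $\mathrm{sp}$ are closed maps. So the image of $\Phi$ in $S_K$ is closed. By $(*)$ it contains $Z_j(k)$, hence $\overline{Z_j}$.

By Lemma 5, choose a closed point $x_{j+1}\in\overline{Z_j}\setminus Z_j$. Then $U_K\cap\mathrm{sp}^{-1}(x_{j+1})$ is nonempty. Inside a suitable affinoid open of $U_K$ it is a nonempty constructible set, so it contains a classical point [Hu, §4]. Lift that point to infinite level to obtain $\xi_{j+1}$.

By (F2), the Newton polygon of $A$ strictly specializes at each step. So the process stops. ∎

## 6. Prime-to-$p$ monodromy

**Proposition 7.** *Let $b$ be ℚ-non-basic. Then $\mathcal C(\Pi_b)$ is spanned by functions each of which is invariant under $M^{\rm sc}(\mathbb Q_\ell)$ for some large $M$.*

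*Proof.* We may assume $K^p=K_\ell K^{p,\ell}$. Let $c\in\Pi_b$ lie above a component $Z$ of $C_b$. Let $M_c\subset G_{\mathbb Q_\ell}$ be the identity component of the Zariski closure of the geometric $\ell$-adic monodromy group of $Z$. It is semisimple [D2, 3.4.13].

*Step 1: $M_c$ is normal, and $M_c^{\rm sc}(\mathbb Q_\ell)$ fixes $c$.* Let $U\subset K^{p,\ell}\times H_b$ be an open subgroup. Let $N\subset G(\mathbb Q_\ell)$ be the stabilizer of the image of $c$ in $\Pi_b/U$. It is closed. It is cocompact, since $\Pi_b/UK_\ell$ is finite.

The group $N\cap K_\ell$ is the monodromy group of a connected finite étale cover of $Z$. So $N$ normalizes $M_c$. The normalizer of $M_c$ is reductive, and Lemma 2 shows that $M_c$ is normal in $G_{\mathbb Q_\ell}$. In particular $M_c$ depends only on $Z$.

The Lie algebra of $N\cap K_\ell$ has semisimple algebraic hull $\mathrm{Lie}\,M_c$, so it equals that hull. Thus $N$ contains an open subgroup of $M_c(\mathbb Q_\ell)$. Since $G(\mathbb Q_\ell)/N$ is compact and $M_c$ is normal, the kernel of the action of $M_c^{\rm sc}(\mathbb Q_\ell)$ on $G(\mathbb Q_\ell)/N$ is open.

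An open normal subgroup of this split simply connected group contains all root subgroups, so it is the whole group. As $U$ was arbitrary, $M_c^{\rm sc}(\mathbb Q_\ell)$ fixes $c$.

It now suffices to show that $M_c$ is large. Suppose it projects trivially to a ℚ-simple factor, with Lie algebra $\mathfrak g_1\subset\mathrm{End}(V)$. Apply Proposition 6, with $e$ the set of components above $Z$.

*Step 2: the geometric monodromy of each $Z_j$ on $\mathfrak g_1\otimes\mathbb Q_\ell$ is finite.* For a component $c'$ of any Igusa variety, let $\Gamma(c')\subset K_\ell$ be the stabilizer of $c'$ modulo $K^{p,\ell}$. It is a normal subgroup of the $\ell$-adic monodromy group of the leaf component below $c'$.

By Goursat's lemma, the quotient is a subquotient of both a compact $p$-adic and a compact $\ell$-adic Lie group. Hence it is finite. Equivariance gives $\Gamma(c_j)\subset\Gamma(s_{z_j}c_j)$. Therefore $M_{c_j}\subset M_c$.

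*Step 3: contradiction.* Let $\varepsilon$ be a $G$-equivariant projector of $\mathrm{End}(V)$ onto $\mathfrak g_1$. Call $x\in S_K(k)$ *good* if $\mathrm{End}^0(A_x)$ contains a ℚ-subspace $\mathfrak h$ of dimension $\dim\mathfrak g_1$ whose $\ell$-adic and crystalline realizations are fixed by $\varepsilon$. By Proposition 3, the basic point $x_r$ is good: take the corresponding factor of $\mathrm{Lie}\,I$.

Suppose $x_{j+1}$ is good, with subspace $\mathfrak h$. Choose a smooth connected curve $T\to\overline{Z_j}$ whose image contains $x_j$ and $x_{j+1}$. By Step 2, after a finite étale cover the geometric monodromy of $T$ on $\mathfrak g_1\otimes\mathbb Q_\ell$ is trivial.

Descend $T$, a point above $x_{j+1}$, and $\mathfrak h$ to a finite field. Then the arithmetic fundamental group fixes $\mathfrak h$ pointwise. By the Tate conjecture for endomorphisms over function fields, proved by Zarhin and by Mori (see [MB, Chapter XII]),
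$$\mathfrak h\subset\mathrm{End}^0(A_{x_{j+1}})\cap\bigl(\mathrm{End}^0(A_T)\otimes\mathbb Q_\ell\bigr)=\mathrm{End}^0(A_T).$$
The equations $\varepsilon(h)=h$ are equalities of horizontal sections. They hold at one point, so they hold on all of $T$. Thus $x_j$ is good.

By induction $x_0$ is good. Its isocrystal attached to $\mathfrak g_1$ is then spanned by Frobenius-invariant vectors. So $b$ is basic in that factor, a contradiction. ∎

## 7. Proof of Theorem B

Let $\mathcal B\subset\mathrm{Bun}_{\tilde G}$ be the open substack given by $B(\tilde G,\tilde\mu)\cong B(G,\mu)$, and pull $\mathcal F$ back to it. The spaces $\widetilde{\mathcal M}_b$ and $\mathrm{Fl}$ are the same for $\tilde G$ as for $G$, so they map to $\mathcal B$.

The next lemma uses the argument by which [GL] prove connectedness of period domains.

**Lemma 8.** *For $Y=\widetilde{\mathcal M}_b$ or $Y=\mathrm{Fl}$, the basic locus $Y^{\rm bas}$ is dense and connected.*

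*Proof.* Let $H$ be a compact open pro-$p$ subgroup of $\tilde J_b$, respectively of $\tilde G(\mathbb Q_p)$. By (F5), the stack $[Y/H]$ and its finitely many Newton strata are cohomologically smooth. The stratum of $b'$ has codimension $d_{b'}$.

For the inclusion $i$ of a non-basic stratum, $i^!\Lambda$ is therefore concentrated in degree $2d_{b'}\ge2$. Removing these strata one at a time, closed strata first, does not change $H^0(-,\Lambda)$ of any open substack. So $Y^{\rm bas}$ is dense, and $|Y^{\rm bas}|/H$ is connected for every $H$.

Suppose $|Y^{\rm bas}|=U_1\sqcup U_2$, with both parts open and nonempty. The quotient map by $H$ is open and closed. So both parts surject onto $|Y^{\rm bas}|/H$. This is impossible once $H$ is so small that some orbit lies in $U_1$. ∎

**Step 1: determinants.** Let $\mathcal E_0$ be the basic $\tilde G$-bundle in $\mathcal B$. On both spaces $Y$, the determinant of the universal bundle $\mathcal E$ is constant. On $\widetilde{\mathcal M}_b$ it is the determinant of the graded bundle. On $\mathrm{Fl}$ it is a fixed modification of the trivial $D$-bundle.

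We thus obtain an isomorphism $\delta:\det\mathcal E\cong\det\mathcal E_0$ over $Y$. The group $\tilde J_b$, respectively $\tilde G(\mathbb Q_p)$, multiplies $\delta$ by $\det$.

Over $Y^{\rm bas}$, the isomorphisms $\mathcal E\cong\mathcal E_0$ with determinant $\delta$ form a $J_\beta^{\rm sc}$-torsor. A section of $\mathcal F$ gives an equivariant locally constant function from this torsor to $\mathcal C(\Pi_\beta)$.

Suppose the section is invariant under $M^{\rm sc}(\mathbb Q_\ell)$ for some large $M$. By Lemma 4(1), the function takes values in $\mathcal C(\overline\Pi)$, on which $J_\beta^{\rm sc}$ acts trivially. It therefore descends to $Y^{\rm bas}$. By Lemma 8 it is constant.

**Step 2: two maps out of $\overline\Pi$.** By Proposition 7 and linearity, Step 1 applies to $\tilde v$ for every $v\in\mathcal C(\Pi_b)$. Taking the constant value gives a unital algebra homomorphism $\mathcal C(\Pi_b)\to\mathcal C(\overline\Pi)$. It corresponds to a continuous map
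$$r:\overline\Pi\to\Pi_b.$$
This map is equivariant for $G(\mathbb A_f^p)\times J_b$, where $J_b$ acts on $\overline\Pi$ through $\mathrm{ab}$.

By Proposition 6, applied at the last point of the chain, the image of $r$ meets every nonempty open and closed subset of $\Pi_b$. Since $\overline\Pi$ is compact, $r$ is surjective.

Each $u\in\mathcal C(P)$ is a locally constant function on $\mathrm{Sh}^\circ_{K^p}$ for small $K^p$. So it defines an element of $\mathcal F(\mathrm{Fl})$, invariant under $G^{\rm sc}(\mathbb Q_\ell)$. Step 1 gives in the same way a $G(\mathbb A_f^p)\times A_p$-equivariant map
$$r':\overline\Pi\to P.$$
By Lemma 4(2), $r'$ is bijective.

**Step 3: comparison.** Let $t\in\mathrm{Fl}(C)$ be given with an isomorphism $\mathcal E_t\cong\mathcal E_b$. Such points exist by $(*)$, since $\Pi_b\ne\emptyset$ by Step 2. The inclusion of the Hodge–Tate fibre gives a continuous map
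$$c_t:\Pi_b\to P.$$

Lift the isomorphism to the $\tilde G$-bundles. It defines a point $(t,0)$ of $W=\mathrm{Fl}\times_{\mathcal B}\widetilde{\mathcal M}_b$. On $W$, the two isomorphisms $\delta$ differ by a continuous function to $D(\mathbb Q_p)$. Let $a$ be its value at $(t,0)$.

Fix $u\in\mathcal C(P)$. The pullbacks to $W$ of the sections $u$ and $\widetilde{u\circ c_t}$ have the same stalk at $(t,0)$. So they agree on an open neighbourhood of this point. Shrink it so that the ratio of the two $\delta$'s is congruent to $a$ modulo the open stabilizer of $u\circ r'$.

The map $W\to\mathrm{Fl}$ is open. By Lemma 8, the neighbourhood therefore contains a basic point. Evaluating the two sections there gives
$$u(c_t(r(q)))=u(r'(aq))\qquad\text{for all }q\in\overline\Pi.$$
As $u$ was arbitrary, $c_t\circ r=r'\circ a$, which is bijective. Since $r$ is surjective, both $r$ and $c_t$ are bijective.

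Thus $c_t=r'\circ a\circ r^{-1}$ is an equivariant homeomorphism, for every such $t$. This proves Theorem B. ∎

## 8. Proof of Theorem A

**Hodge type.** The torsor in (F3) identifies $|S_K^b|$ with the quotient of $|\mathrm{Ig}^b_{K^p}\times X(b)|$ by $J_b$. It is flat with zero-dimensional fibres. So a point of the source is the generic point of an irreducible component exactly when its image is.

The connected components of $\mathrm{Ig}^b_{K^p}$ are irreducible. Hence
$$\mathrm{Irr}(S_K^b)=J_b\backslash\bigl(\Pi_b/K^p\times\mathrm{Irr}\,X(b)\bigr)=\coprod_{[Y]}\ \Pi_b/(K^p\times\mathrm{Stab}\,Y),\tag{3}$$
where $[Y]$ runs over $J_b\backslash\mathrm{Irr}\,X(b)$.

Fix $Y$ and $g\in Y(k)$. Apply $(*)$ to the leaf of $g^{-1}b\sigma(g)$, obtaining a point $t$. For $c\in\Pi_b$, the image of $c\times\{g\}$ in $S_K$ lies in the component of $\mathscr S_K$ given by $c_t(c)\in P/K$.

By Theorem B, Lemma 1(2) and equation (2), the map $c_t$ identifies the term of (3) indexed by $Y$ with $\pi_0(\mathscr S_K)$. So each orbit $[Y]$ contributes exactly one irreducible component to each $S^{+,b}$. This is the first bijection.

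For the second, the same argument applies to stabilizers of connected components. It identifies the $J_b$-orbits on $\Pi_b/K^p\times\pi_0X(b)$ with
$$\pi_0(\mathscr S_K)\times J_b\backslash\pi_0X(b).$$
The map from $S_K^b$ to this discrete set is continuous. Each fibre is the image of a single product of two connected components, so it is nonempty and connected.

**Abelian type.** Take $\mathscr S^+\to\mathscr S_2^+$ as in (F7). It induces a continuous surjection $\phi:S^{+,b}\to S_2^{+,b}$ over $J_{\rm ad}\backslash|X_{\rm ad}|$. Here the subscript denotes the objects attached to the adjoint group.

By the Hodge type case and Lemma 1(3), the generic points $\eta_i$ of $S^{+,b}$ correspond bijectively to the orbits $[Y_i]$ of irreducible components of $X_{\rm ad}$. The closures of the points $\phi(\eta_i)$ cover $S_2^{+,b}$.

Suppose $\phi(\eta_i)$ specializes to $\phi(\eta_j)$. The set $J_{\rm ad}Y_i$ is a locally finite union of components, hence closed. So it contains $Y_j$, which forces $i=j$. Thus the $\phi(\eta_i)$ are distinct and are exactly the generic points of $S_2^{+,b}$.

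Finally, consider
$$\pi_0(S^{+,b})\to\pi_0(S_2^{+,b})\to J_{\rm ad}\backslash\pi_0X_{\rm ad}.$$
The first map is surjective and the composite is bijective. So the second map is bijective. Lemma 1(3), applied to the group of abelian type, finishes the proof. ∎

## 9. Proof of Corollary C

(1) By [GLX, Theorem 1.2], $\kappa$ identifies $\pi_0X(b)$ with a coset of $\pi_1(G)^\sigma_{\Gamma_0}$. By Lemma 1(1), $J_b$ acts transitively on it.

(2) The group $J_b$ is transitive on $\pi_0X(b)$ [CKV]. The variety $X(b)$ is equidimensional [T], and it has $\dim V_\mu(\lambda_b)_{\rm rel}$ orbits of irreducible components [ZZ, N]. For a split adjoint group this is a weight multiplicity in a minuscule representation, so it equals $1$.

(3) By Lemma 1(3) we may work with the unitary group, which becomes $\mathrm{GL}_n$ over $L$, and with $\mu=(1,0,\dots,0)$. The Iwahori–Weyl group consists of the permutations $w$ of $\mathbb Z$ with $w(a+n)=w(a)+n$. Frobenius acts by conjugation by a reflection $\tau:a\mapsto c-a$.

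The parahoric corresponds to a $\tau$-stable periodic partition of $\mathbb Z$ into intervals. Modulo $n$, there are self-conjugate blocks of sizes $n_0,n_1$, possibly zero, and conjugate pairs of blocks of sizes $d_i$.

The admissible set consists of elements $w_S$ indexed by the nonempty subsets $S\subset\mathbb Z/n$. The element $w_S$ moves each integer with residue in $S$ to the next such integer, and fixes the other integers. We have
$$\mathrm{length}(w_S)=n-|S|,\qquad\sigma(w_S)=w_{\tau S}^{-1}.$$

By [HR, §6], $\breve K\mathrm{Adm}(\mu)\breve K$ is the disjoint union of the sets of $\breve K$-$\sigma$-conjugates of $\breve Iw_S\breve I$. Here $w_S$ runs over the admissible elements that are minimal in their coset $W_Kw_S$. Minimality says that $w_S^{-1}$ is increasing on each block. Equivalently, $S$ meets each block $B$ in an initial segment, say of length $a_B$.

*Case 1: $S\cap\tau S$ contains the residue of some $a$.* Both $w_S$ and $w_{\tau S}$ map $\mathbb Z_{\ge a}$ onto $\mathbb Z_{\ge a+1}$. So for $g\in\breve Iw_S\breve I$, the element $g\sigma(g)$ preserves a lattice of the standard chain. Hence $g$ is basic.

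*Case 2: $S\cap\tau S=\emptyset$.* Put $j=|S|$. Then $w_S\sigma(w_S)$ is a product of two shifts with disjoint supports. The Newton point of $w_S$ has the entries $1/(2j)$ and $-1/(2j)$, each $j$ times, and its other entries are zero. This gives the slopes $\frac12\pm\frac1{2j}$ on the abelian variety.

In this case $\langle2\rho_G,\nu\rangle=n-j=\mathrm{length}(w_S)$. So $w_S$ is $\sigma$-straight, and $\breve Iw_S\breve I$ is a single $\breve I$-$\sigma$-conjugacy class [He].

It follows that $X(b)$ is a finite union of discrete $J_b$-orbits. They are indexed by the minimal $w_S$ with $|S|=j$ and $S\cap\tau S=\emptyset$. In particular $X(b)$ has dimension zero, so its irreducible and connected components agree.

The reflection $\tau$ turns initial segments into final segments. So the orbits correspond to the families of nonnegative integers $(a_B)$ with
$$\sum_Ba_B=j,\qquad a_B+a_{\tau B}\le|B|.$$
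The stated polynomial is the generating function of these families. Theorem A completes the proof. ∎
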